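\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\def\fourcol{$4$\textsc{-colorability}}

\begin{document}

\title[Vertex $4$-colorability of $H$-free graphs]{Complexity dichotomy for vertex \\ $4$-colorability of $H$--free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complexity of coloring $H$-free graphs with four colors, for every graph $H$. The problem is polynomial-time solvable if $H$ is an induced subgraph of $P_6+rP_2$, $rP_4$ or $P_5+P_3+rP_1$ for some $r$, and NP-complete otherwise. This settles an open problem and extends the theorem of Chudnovsky, Spirkl and Zhong on $P_6$-free graphs.
\end{abstract}

\maketitle

\section{Introduction}

A graph is \emph{$k$-colorable} if its vertices can be given colors from $[k]=\{1,\ldots,k\}$ so that adjacent vertices get different colors. It is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$. We write $P_t$ for the path on $t$ vertices, $+$ for disjoint union, and $rH$ for the union of $r$ disjoint copies of $H$.

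For every $k\ge3$, deciding $k$-colorability of $H$-free graphs is NP-complete unless $H$ is a \emph{linear forest}, that is, a disjoint union of paths \cite{EHK,Hol,LG}. Kami\'nski and Lozin \cite{KL} (see also \cite{HKLSS}) solved the problem in polynomial time for $H=P_5$ and every $k$, even when each vertex has its own list of colors. The same holds for $P_5+rP_1$ \cite{CGKP} and for $rP_3$ \cite{CHS,HLS}. For $k\ge 6$, Rz\k{a}\.zewski \cite{Rz} recently proved NP-hardness for $H=P_4+P_2$. For $k=3$, every linear forest admits a quasi-polynomial algorithm \cite{PPR}.

For four colors, the connected case is understood. Huang \cite{Huang} showed that \fourcol\ is NP-complete for $P_7$-free graphs, and Chudnovsky, Spirkl and Zhong \cite{CSZ} gave a polynomial-time algorithm for $P_6$-free graphs. As far as we know, no disconnected linear forest has been classified beyond what follows from the results above. Already $P_4+P_2$ and $P_6+P_1$ are open, and Galby, de Lima, Munaro and Nikabadi \cite{GLMN} point out that even $3$-colorability of $2P_4$-free graphs has resisted polynomial-time algorithms. Table~\ref{before} shows the situation. The general question is the following; see \cite{GJPS,CHS}.

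\begin{table}[ht]
\begin{tabular}{|c||c|c|c|c|c|c|c|}
\hline
$F=$ & none & $rP_1$ & $P_2$ & $rP_2$ & $P_3$ & $P_3+P_2$ & $P_4$ \\ \hline\hline
$t=4$ & P & P & ? & ? & ? & ? & ? \\ \hline
$t=5$ & P & P & ? & ? & ? & ? & ? \\ \hline
$t=6$ & P & ? & ? & ? & ? & ? & ? \\ \hline
$t\ge7$ & NPc & NPc & NPc & NPc & NPc & NPc & NPc \\ \hline
\end{tabular}
\vspace*{.2cm}
\caption{Earlier results on $4$-colorability of $(P_t+F)$-free graphs.}\label{before}
\end{table}

\begin{problem}
For which graphs $H$ can \fourcol\ of $H$-free graphs be decided in polynomial time?
\end{problem}

We answer this question for every $H$ (Theorem~\ref{main}). The polynomial cases are the induced subgraphs of $P_6+rP_2$, $rP_4$ and $P_5+P_3+rP_1$. Our algorithms also work when some vertices are colored in advance.

The starting point is the key idea of \cite{KL}. There, only edges whose ends have a common available color are regarded as essential. Two essential edges leaving the neighborhood of a vertex form a $P_5$ with that vertex, unless they touch. Hence such edges touch a great deal, and branching destroys them all. In Section~\ref{sec_rep} we turn this into a general reduction: every small configuration is either destroyed, or has many copies with no essential edges between them. The same path through a common neighbor then controls the remaining instance (Lemma~\ref{path}).

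\section{Preliminaries}

Throughout, $H$ is a fixed linear forest, and \emph{bounded} means bounded by a function of $H$. The input graph $G$ is $H$-free, hence $P_\ell$-free for $\ell=2|V(H)|$. We assume that $G$ contains no $K_5$, as otherwise it is not $4$-colorable.

An \emph{instance} is the graph $G$ with a proper coloring of some of its vertices by colors from $[4]$. These vertices are \emph{precolored} and the others are \emph{free}. We ask for a $4$-coloring that extends the precoloring. The \emph{list} $L(v)$ of a precolored vertex consists of its color. The list of a free vertex consists of the colors that appear on none of its precolored neighbors. A coloring of a set of free vertices always means a proper coloring from the lists.

Instances are kept in \emph{simplified form} by two rules. If a free vertex has at most one color in its list, we precolor it or discard the instance. If $x,y,z$ is a triangle of free vertices with two-element lists, $L(x)=L(y)$, and $L(z)$ meets $L(x)$, then $z$ needs a color outside $L(x)$, so again we precolor it or discard the instance. We call the latter the \emph{triangle rule}. As in \cite{KL}, a set of instances is \emph{compatible} with an instance if the latter is colorable exactly when some member of the set is.

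A free vertex is \emph{small} if its list has two colors, and \emph{big} otherwise. The two-element lists form three complementary pairs $\{A,A^c\}$, and the \emph{class} of a small vertex is the pair containing its list. An edge between free vertices is \emph{essential} if the lists of its ends intersect. So the ends of a non-essential edge are small and have complementary lists. We abbreviate $\{1,2\}$ to $12$, and so on.

Two disjoint sets are \emph{complete} (\emph{anticomplete}) if all (no) edges between them are present. A vertex outside a set is \emph{mixed} on it if it is neither complete nor anticomplete to it. A \emph{module} is a set on which no vertex is mixed. A \emph{join} is a graph whose vertices split into two nonempty sets that are complete to each other.

\begin{theorem}\label{known}
The following problems can be solved in polynomial time:
\begin{itemize}
\item[(a)] coloring from lists of size at most two (by $2$-\textsc{SAT});
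\item[(b)] coloring $P_5$-free graphs from lists contained in $[4]$ \cite{KL,HKLSS};
\item[(c)] coloring $(P_6+rP_3)$-free graphs from lists contained in a fixed set of three colors, for every fixed $r$ \cite{CHSZ};
\item[(d)] extending a precoloring of a $P_6$-free graph to a $4$-coloring \cite{CSZ}.
\end{itemize}
\end{theorem}

A family of sets \emph{shatters} a set $U$ if every subset of $U$ is the intersection of $U$ with a member of the family. Its \emph{VC-dimension} is the largest size of a shattered set.

\begin{theorem}[\cite{VC}]\label{sample}
For all $d$ and $\delta>0$ there is $p$ with the following property. Let $\nu$ be a probability distribution on a finite set and $\mathcal R$ a family of its subsets with VC-dimension at most $d$. Then there is a sequence of $p$ elements such that, for every $R\in\mathcal R$, the fraction of terms lying in $R$ differs from $\nu(R)$ by less than $\delta$.
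\end{theorem}

\begin{lemma}\label{traces}
The neighborhoods of the vertices of $G$ form a family of bounded VC-dimension $d$. They have at most $(q+1)^d$ different intersections with any set of $q$ vertices.
\end{lemma}

\noindent\emph{Proof}. As $G$ is $(P_\ell,K_5)$-free, it has a proper coloring with at most $(\ell-1)^3$ colors \cite{Gy}. A large shattered set therefore contains a large independent set $\{v_1,v_2,\ldots\}$. For $i<j$, choose $u_{ij}$ whose neighbors in this set are exactly $v_i,v_j$. By Ramsey's theorem we may pass to $\ell$ indices for which all $u_{ij}$ have the same color. Then $v_1u_{12}v_2u_{23}\ldots v_\ell$ is an induced path, a contradiction. The second statement is the Sauer--Shelah lemma \cite{Sauer}. \qed

\section{Replicating patterns}\label{sec_rep}

Fix a bounded set $D$ of precolored vertices and a bounded integer $h\ge2$. A \emph{pattern} is a graph on at most $h$ numbered \emph{positions}, each carrying a nonempty \emph{label} contained in $[4]$ and a subset of $D$. An \emph{occurrence} is an embedding of the pattern in $G$ as an induced subgraph such that each label is contained in the list of the image, and each subset of $D$ is the neighborhood of the image in $D$. The number of patterns is bounded. Precoloring more vertices only shrinks lists, so it creates no new occurrences.

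Two occurrences \emph{clash} if they have positions, one in each, such that either
\begin{itemize}
\item the images are adjacent and the labels intersect, or
\item the images are equal and the labels are not the same singleton.
\end{itemize}
A sequence $\pi_1,\ldots,\pi_h$ of patterns, with repetitions allowed, is \emph{blocked} if every $\pi_i$ occurs but one cannot choose pairwise non-clashing occurrences of $\pi_1,\ldots,\pi_h$. An instance with no blocked sequence is \emph{replicating}.

Put $\delta=1/(4h^4)$, and let $p$ be given by Theorem~\ref{sample} for $\delta$ and the number $d$ of Lemma~\ref{traces}. There are two kinds of \emph{moves}. The first precolors one free vertex. The second is specified by a sequence of $p$ vertices, a list $\Lambda$ and a color. It gives this color to every free vertex with list $\Lambda$ that is adjacent to at least $2\delta p$ terms of the sequence. The number of moves is polynomial.

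\begin{claim}\label{moves}
There is a bounded $p'$ with the following property. Let $\pi_1,\ldots,\pi_h$ be a blocked sequence with the largest total size of labels, and let $\varphi$ be a coloring of the instance. Then at most $p'$ moves agreeing with $\varphi$ together destroy all occurrences of some $\pi_i$.
\end{claim}

\noindent\emph{Proof}. Enlarging labels cannot remove a clash. So by maximality, in every occurrence of every $\pi_i$ the labels are equal to the lists. Hence clashing occurrences share a free vertex or are joined by an essential edge.

Consider only moves that agree with $\varphi$. A move \emph{hits} an occurrence if it precolors one of its vertices, or if it is of the first kind and removes a color from the list of one of its vertices. In both cases the occurrence is destroyed. We first show that, for some $i$, every distribution on the occurrences of $\pi_i$ admits a move that hits a random occurrence with probability at least $\delta$.

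Suppose not, and let $\nu_i$ be a counterexample for each $i$. Draw the occurrences independently from $\nu_1,\ldots,\nu_h$. Two of them always clash. Thus there are $i\neq j$, a position of $\pi_i$ and a position of $\pi_j$, whose random images $x$ and $y$ clash in one fixed way with probability at least $h^{-4}=4\delta$. If this way is equality, then $x$ equals some fixed free vertex with probability at least $4\delta$. Precoloring that vertex contradicts the choice of $\nu_i$.

So $xy$ is an essential edge with probability at least $4\delta$. Let $\Lambda,\Lambda'$ be the two labels, where by symmetry $|\Lambda|\le|\Lambda'|$. They intersect and there are only four colors, so $|\Lambda\setminus\Lambda'|\le1$. Let $g(v)$ be the probability that $y$ is adjacent to $v$. Then $g(x)\ge3\delta$ with probability at least $\delta$. Apply Theorem~\ref{sample} to the distribution of $y$. Let $T$ be the set of vertices with list $\Lambda$ that are adjacent to at least $2\delta p$ terms of the resulting sequence. Then $g>\delta$ on $T$, and $x\in T$ with probability at least $\delta$. If $\varphi(v)\in\Lambda'$ for some $v\in T$, then precoloring $v$ contradicts the choice of $\nu_j$. Otherwise $\varphi$ gives all of $T$ the only color of $\Lambda\setminus\Lambda'$. Precoloring $T$ is then a move of the second kind, contradicting the choice of $\nu_i$.

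By the minimax theorem, there is a distribution on moves that hits each occurrence of $\pi_i$ with probability at least $\delta$. Associate with each occurrence the set of moves hitting it. Any $q$ moves are specified using at most $qp$ vertices. Which of them hit an occurrence is determined by the lists of its vertices and by their adjacencies and equalities with these $qp$ vertices. By Lemma~\ref{traces} there are at most $(16(qp+1)^{d+1})^h$ possibilities, fewer than $2^q$ for large $q$. So the associated sets have bounded VC-dimension, and Theorem~\ref{sample} gives a bounded number of moves that hit every occurrence of $\pi_i$. \qed

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\sc Procedure $\Pi$}

\smallskip
{\sc Step 1}. If the instance is replicating, return it.

{\sc Step 2}. Choose a blocked sequence $\pi_1,\ldots,\pi_h$ with the largest total size of labels.

{\sc Step 3}. For every set of at most $p'$ moves, perform them together and simplify. Keep the result if it is an instance in which some $\pi_i$ no longer occurs.

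{\sc Step 4}. Apply $\Pi$ to every instance kept, and return all the outputs.
\end{minipage}}

\begin{lemma}\label{replicate}
{\sc Procedure $\Pi$} runs in polynomial time and returns a set of replicating instances compatible with its input.
\end{lemma}

\noindent\emph{Proof}. The procedure only extends the precoloring, and by Claim~\ref{moves} every coloring survives in some branch. Each step takes polynomial time by exhaustive search. The set of occurring patterns shrinks in every recursive call, so the depth is bounded. \qed

\medskip
Branching on a vertex that touches many copies of a configuration underlies the quasi-polynomial algorithms of \cite{GL,PPR,GLMN}. The combination of minimax and VC-dimension, which makes the branching polynomial here, is borrowed from Bousquet, Lagoutte and Thomass\'e \cite{BLT}.

We use replicating instances through the following notion, in which $r\ge1$ is the parameter of $H$. Let $S$ be a bounded set of vertices, regarded as a pattern whose labels are the lists. If $h$ is large enough, Ramsey's theorem gives pairwise non-clashing occurrences $S_0,\ldots,S_{r+4}$ with the following property. Writing $v_i$ for the copy of $v$ in $S_i$, for all free $u,v\in S$ the adjacency of $u_i$ and $v_j$ is the same for all $i<j$. We call this a \emph{model} of $S$. All our sets $S$ have size bounded independently of $h$, so $h$ can be fixed in advance.

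Free vertices $u,v\in S$ are \emph{cross-adjacent} if $u_i$ is adjacent to $v_j$ for some $i\ne j$. In that case they are small and have complementary lists, and we call both of them \emph{linked}. Moreover, one of $u_0,u_{r+4}$ is then adjacent to all of $v_1,\ldots,v_{r+3}$; we call it a \emph{hub} for $v$. Big vertices are never linked. Being linked depends on the model, and models appear only in proofs, not in the algorithms.

\section{Excluding $P_6+rP_2$}\label{sec_p6}

In this section $H=P_6+rP_2$. If $G$ is $P_6$-free, Theorem~\ref{known}(d) applies. Otherwise let $D$ be the vertex set of an induced $P_6$. We try all colorings of $D$ and run {\sc Procedure $\Pi$}, so we may assume that the instance is replicating. By Theorem~\ref{known}(c), we can solve every subproblem that involves only three colors. Hence we can also decide whether a join is colorable, by trying all ways of dividing the colors between its two sides.

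\begin{lemma}\label{path}
Fix a model of a set $S$, and let $stu$ be an induced path of free vertices of $S$.
\begin{itemize}
\item[(i)] If some $w\in D$ is adjacent to $s$ and not to $t,u$, then one of $s,t,u$ is linked.
\item[(ii)] If $s$ is linked, then $t$ and $u$ are cross-adjacent, or one of them is linked and has the class of $s$.
\end{itemize}
Consequently,
\begin{itemize}
\item[(iii)] if an induced path in $S$ starts at a linked vertex and has only essential edges, then one of its last two vertices is linked and has the class of the first.
\end{itemize}
\end{lemma}

\noindent\emph{Proof}. Suppose that (i) or (ii) fails; in case (ii), let $w$ be a hub for $s$. In both cases no two of $s,t,u$ are cross-adjacent. Also, for $1\le i\le r+2$, the vertex $w$ is adjacent to $s_i$ and not to $t_i,u_i$. Then the path $u_1t_1s_1ws_2t_2$ and the edges $t_iu_i$ with $3\le i\le r+2$ induce $H$, a contradiction. For (iii), take the last linked vertex of that class on the path. By (ii), it is not followed by two more vertices. \qed

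\medskip
The components of the graph induced by the free vertices can be colored independently. Let $W$ be one of them. We may assume that $W$ is not a join and has a big vertex and an edge. So $W$ has an essential edge. Its copies in a model are pairwise anticomplete, and hence they are not anticomplete to $D$. Thus some $w\in D$ has a neighbor in $W$.

A nonempty set $Z$ of colors is \emph{forbidden} for a set $M\subseteq W$ if $M$ has no coloring avoiding $Z$. This can be tested in polynomial time, as at most three colors remain.

\begin{lemma}\label{threecolors}
If $W$ has no induced path $stu$ with $w$ adjacent to $s$ and not to $t,u$, then colorability of $W$ can be decided in polynomial time.
\end{lemma}

\noindent\emph{Proof}. Let $w$ have color $4$. Every component $M$ of $W\setminus N(w)$ is a module of $W$, and its neighbors form a nonempty subset of $N(w)$. Replace $M$ by an independent set of vertices with the same neighbors: one vertex with list $Z$ for every forbidden $Z\subseteq[3]$. A coloring of $W\cap N(w)$ extends to the new vertices exactly when it extends to $M$. The new graph arises from an induced subgraph of $G$ by adding non-adjacent twins. As $H$ has no such twins, the new graph is $H$-free. All its lists lie in $[3]$, so Theorem~\ref{known}(c) applies. \qed

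\medskip
From now on we fix a path $s^*t^*u^*$ as in Lemma~\ref{threecolors}, with $w$ adjacent only to $s^*$. Since $W$ and its complement are connected, Gallai's theorem \cite{Gal} says that the maximal proper modules partition $W$. We call them \emph{parts}; they can be found in polynomial time. Every proper module lies in a part. In particular, for any two parts, some vertex outside both is complete to one and anticomplete to the other.

\begin{lemma}\label{certificate}
For every edge $yz$ between different parts there is a bounded set $C(yz)\supseteq\{y,z\}$ such that $y$ or $z$ is linked in every model of every set containing $C(yz)$.
\end{lemma}

\noindent\emph{Proof}. Let $M_0=\{y,z\}$, and obtain $M_j$ from $M_{j-1}$ by adding all vertices of $W$ mixed on it. These new vertices form \emph{level} $j$. Each $M_j$ is connected. The process ends with a module containing $y$ and $z$, that is, with $W$.

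The number of levels is bounded; the argument is in the spirit of the chains of \cite{CKOS}. A vertex of level $j\ge2$ is complete or anticomplete to $M_{j-2}$. Call the level \emph{dense}, and pick such a vertex in it, if it has a vertex complete to $M_{j-2}$. Vertices picked in dense levels of the same parity form a clique, so at most eight levels are dense. In a level $j\ge2$ that is not dense, every vertex has a neighbor in level $j-1$ and none in $M_{j-2}$. So $\ell$ consecutive such levels would give an induced $P_\ell$.

Put $C_y=C_z=\{y,z\}$. A vertex $s$ of level $j$ starts an induced path $stu$ with $t,u\in M_{j-1}$; put $C_s=\{s\}\cup C_t\cup C_u$. These sets are bounded. Consider a model of a set containing $C_s$ in which neither $y$ nor $z$ is linked. By Lemma~\ref{path}(ii) and induction, $s$ is not linked. By Lemma~\ref{path}(i), we can therefore take $C(yz)=C_{s^*}\cup C_{t^*}\cup C_{u^*}$. \qed

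\medskip
In each argument below, we choose a bounded number of vertices. We then take a model of the set consisting of these vertices and of the sets $C(yz)$, for all edges $yz$ among them that join different parts.

A part is \emph{big} if it contains a big vertex. Let $N(M)$ be the set of neighbors in $W$ of a big part $M$; it is nonempty. By Lemma~\ref{certificate}, a vertex of $N(M)$ is linked whenever we choose it together with a big vertex of $M$. In particular, all vertices of $N(M)$ are small, and different big parts are anticomplete.

\begin{lemma}\label{twoclasses}
If $M$ is a big part and $N(M)$ contains vertices of two classes, then no essential edge leaves $M\cup N(M)$.
\end{lemma}

\noindent\emph{Proof}. Suppose $xv$ is an essential edge with $x\in N(M)$ and $v\notin M\cup N(M)$. Choose a big vertex $c\in M$ and a vertex $a\in N(M)$ whose class differs from that of $x$. Choose also a vertex $z$, outside the parts of $c$ and $v$, that is adjacent to exactly one of $c,v$. The vertices $x$ and $a$ are linked. We apply Lemma~\ref{path}(ii) repeatedly.

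First, $x$ is adjacent to $a$, since otherwise $xca$ violates the lemma. If $v$ is linked, then the path $vxc$ shows that $v$ has the class of $x$, and so $L(v)=L(x)$ because $xv$ is essential. Whether or not $v$ is linked, it follows that $a$ is adjacent to $v$, since otherwise $axv$ violates the lemma. By the triangle rule, $v$ is not linked.

Thus $c$ and $v$ are both unlinked and both adjacent to $x$ and $a$. Write $\{c,v\}=\{u,u'\}$ with $z$ adjacent to $u$. By Lemma~\ref{certificate}, $z$ is linked. Let $b\in\{x,a\}$ have a class different from that of $z$. If $z$ is not adjacent to $b$, then $zub$ violates the lemma. If it is, then $zbu'$ does. \qed

\medskip
Each set $M\cup N(M)$ as in Lemma~\ref{twoclasses} induces a join, so we solve it separately and set it aside. For every remaining big part, $N(M)$ lies in one class.

A \emph{block} is a component of the graph induced by the remaining vertices that lie outside the big parts and have the same list. We may assume that all blocks are bipartite. A block and its vertices are \emph{attached} if the block contains a neighbor of a big part, and \emph{loose} otherwise.

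\begin{lemma}\label{attached}
Attached vertices of different classes are non-adjacent.
\end{lemma}

\noindent\emph{Proof}. Suppose $x$ is adjacent to $x'$, and their blocks $B,B'$ are attached and of different classes. Let $c,c'$ be big vertices with neighbors in $B,B'$, respectively. Take a shortest path from $c$ to $x'$ with interior in $B$. Its interior is nonempty, since $c$ has no neighbor outside its part in the class of $B'$. Let $y$ be its last interior vertex. Similarly, a shortest path from $y$ to $c'$ with interior in $B'$ has nonempty interior. Both paths are induced, hence bounded, and all their edges are essential.

The second vertex of the first path is linked, so $y$ is linked by Lemma~\ref{path}(iii). But neither of the last two vertices of the second path has the class of $y$, contrary to Lemma~\ref{path}(iii). \qed

\medskip
We now build a $2$-\textsc{SAT} formula $\Phi$. It has a variable for the color of each loose vertex, with the usual clauses for edges between loose vertices. Let $M$ be a remaining big part whose neighbors have class $\{A,A^c\}$. For each nonempty $Y$ contained in $A$ or in $A^c$, there is a variable $[M,Y]$, called a \emph{promise}. It says that some color of $Y$ does not appear on $N(M)$. For every forbidden set $Z$ of $M$, we add the clause
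\[
[M,Z\cap A]\vee[M,Z\cap A^c],
\]
omitting a term whose set is empty.

Let $X_A$ be the set of attached vertices with list $A$. Two kinds of literals impose a \emph{requirement} on the coloring of $X_A$. One is a promise $[M,Y]$ with $Y\subseteq A$. The other says that a loose vertex gets a color $i\in A$; its neighbors in $X_A$ must then avoid $i$. Whenever no coloring of $X_A$ meets the requirements of some one or two literals, we add a clause saying that they are not all true. Clearly $\Phi$ can be built in polynomial time.

\begin{lemma}\label{formula}
The remaining vertices of $W$ are colorable if and only if $\Phi$ is satisfiable.
\end{lemma}

\noindent\emph{Proof}. A coloring gives a satisfying assignment. Conversely, take a satisfying assignment whose set of true promises is minimal. By Lemma~\ref{attached}, it suffices to color each $X_A$ so that the requirements of all true literals are met. The colors on each $N(M)$ then contain no forbidden set, so the coloring extends to $M$. Let $A=12$.

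A \emph{terminal} is a big part or a loose vertex that has a neighbor in $X_A$ and for which a true literal imposes a requirement on $X_A$. The neighbors of a terminal in $X_A$ must all get the same color. The terminal is \emph{fixed} if a true literal prescribes this color. Thus a terminal that is not fixed is a big part, and we represent it by one of its big vertices.

A fixed terminal whose neighbors must avoid $i$ is represented by a vertex $k$ of it with $L(k)\cap A=\{i\}$. A loose terminal represents itself: its list is not $A$, as it would otherwise lie in an attached block. For a big part $M$, with $i=1$ say, such a vertex $k$ also exists. Indeed, by minimality there is a forbidden $Z$ with $Z\cap A=\{1\}$ such that $[M,Z\cap A^c]$ is false or absent. If every list in $M$ containing $1$ contained $2$, then $(Z\setminus\{1\})\cup\{2\}$ would be forbidden too, since we could recolor $1$ to $2$. Then $[M,\{1\}]$ and $[M,\{2\}]$ would both be true, which $\Phi$ excludes.

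Let $\Gamma$ be the graph on $X_A$ and the representatives, with those edges of $G$ that have an end in $X_A$. We need to give its vertices values $1,2$ so that the ends of an edge differ exactly when both lie in $X_A$, and the fixed terminals get their prescribed values. Suppose this is impossible. Then $\Gamma$ has a cycle with an odd number of edges inside $X_A$, or a path between two fixed terminals for which this number has the wrong parity. Choose such a cycle or path $O$ with the fewest vertices.

A chord would give a smaller choice, so $O$ is induced in $\Gamma$. For the same reason, a cycle $O$ has at most one fixed terminal, and a path $O$ has none in its interior. The clauses of $\Phi$ ensure that $O$ has at least three terminals. So $O$ contains the big representative $c$ of a terminal that is not fixed. Let $x$ be a neighbor of $c$ on $O$. The representative of a big part is adjacent in $G$ to no other representative. Hence $O$ is induced in $G$, except that the ends of a path may be adjacent.

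We claim that $G$ has no induced $P_6$ in which every vertex is either free with a list meeting $A$, or precolored with a color in $A\cap L(c)$. All lists on such a path meet both $L(c)$ and $L(x)$. So in a model, one copy of the path and $r$ other copies of the edge $cx$ would induce $H$. This proves the claim.

If $O$ is a cycle, it has at least seven vertices, contrary to the claim. So $O$ is a path. Suppose that its ends $k,k'$ are non-adjacent. By the claim, $O=kxcx'k'$, and the two prescribed values differ. By symmetry, assume that $2\in L(c)$, $2\notin L(k)$ and $2\in L(k')$. By the definition of lists, $k$ has a precolored neighbor $v$ of color $2$. This vertex is adjacent to none of $x,c,x',k'$, so $vkxcx'k'$ contradicts the claim.

Thus $k$ and $k'$ are adjacent, and by the claim $O$ has at most six vertices. So $c$ has a common neighbor $x'$ on $O$ with one of the ends, say $k'$. The vertex $x'$ is linked, and neither $k$ nor $k'$ has its class. By Lemma~\ref{path}(ii) for $x'k'k$, the vertex $k'$ is linked. Then $k'x'c$ violates Lemma~\ref{path}(ii). \qed

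\medskip
This completes the algorithm for $H=P_6+rP_2$. A reduction to $2$-\textsc{SAT} for vertices whose neighbors have complementary lists is also the last step in \cite{CSZ}.

\section{Excluding $rP_4$}\label{sec_p4}

Let $H=rP_4$, and run {\sc Procedure $\Pi$} with $D=\emptyset$. In this section and the next, we then delete the precolored vertices and keep the lists. Let $V_a$ be the set of vertices with color $a$ in their lists, and let $B$ be the set of big vertices. Any two lists in $B\cup V_a$ intersect. So the copies of an induced $P_4$ in this set would be pairwise anticomplete in a model. Hence
\begin{itemize}
\item[(*)] $G[B\cup V_a]$ is $P_4$-free for every color $a$.
\end{itemize}
Only (*) is used below, and we now allow lists to shrink arbitrarily. A vertex with one color left is deleted after this color is removed from the lists of its neighbors. These operations preserve (*).

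\begin{lemma}\label{delete}
Assume (*). Let $K$ be a component of $G[B]$, let $N$ be its set of neighbors, and put $M=K\cup N$. Suppose that for every vertex $v$ and every $a\in L(v)$, the set $M\cup\{v\}$ has a coloring that gives $v$ color $a$. If $G-K$ is colorable, then so is $G$.
\end{lemma}

\noindent\emph{Proof}. Let $\varphi$ be a coloring of $G-K$. Let $F_a$ be the set of vertices of $N\cap V_a$ that have a neighbor of color $a$ outside $M$.

Consider such a neighbor $v$ of a vertex $x\in F_a$. By (*), $x$ is complete to $K$, since otherwise $v,x$ and an edge of $K$ form a $P_4$. Also, $x$ is adjacent to every $y\in N\cap V_a$ that is not adjacent to $v$, since otherwise $vxky$ is a $P_4$ for a neighbor $k\in K$ of $y$. It follows that the outside vertices of color $a$ have nested neighborhoods in $N\cap V_a$, as two incomparable ones would give a $P_4$ of the form $vxyv'$. So a nonempty $F_a$ is the neighborhood in $N\cap V_a$ of one outside vertex of color $a$. Moreover, $F_a$ is complete to $K$ and to $(N\cap V_a)\setminus F_a$.

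A \emph{ban} $(F,a)$, with $F\subseteq N$, prohibits color $a$ on $F$. All vertices of $N$ are small, so a ban \emph{forces} colors by unit propagation. The vertices of $F\cap V_a$ are forced to their other color, and a vertex forced to $b$ forces its neighbors in $N\cap V_b$ to their other color. A ban \emph{breaks} $(F',a')$ if it forces $a'$ on a vertex of $F'$. Reversing a chain of forcings shows that this relation is symmetric. As $N$ is colorable, the usual $2$-\textsc{SAT} argument shows that a set of bans can be obeyed if and only if none of them breaks itself or another.

Put $\beta_a=(F_a,a)$, and $\beta_{k,a}=(N(k)\cap N,a)$ for $k\in K$. We need a coloring of $M$ obeying all four bans $\beta_a$; suppose there is none. The bans $\beta_a$ do not break one another, since $\varphi$ obeys them. By the first two paragraphs and the hypothesis:
\begin{itemize}
\item[(1)] some coloring $\psi_a$ of $M$ obeys $\beta_a$, and so does every coloring of $M$ that uses $a$ outside $F_a$.
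\end{itemize}
Choose a minimal set $I$ of colors such that every coloring of $M$ obeying the bans $\beta_a$, $a\in I$, obeys all four. Then $|I|\ge2$, and $F_a\neq\emptyset$ for $a\in I$.

For distinct $a,b\in I$, the ban $\beta_a$ forces $b$ nowhere. Indeed, a vertex forced to $b$ has color $b$ in $\varphi$ and so lies outside $F_b$, and by (1) we could drop $b$ from $I$. Hence:
\begin{itemize}
\item[(2)] if $a,b\in I$, $k\in K$ and $a\in L(k)$, then $\beta_{k,a}$ does not break $\beta_b$.
\end{itemize}
For $a\ne b$ this follows by symmetry of breaking. For $a=b$, a coloring of $M$ giving $k$ color $a$ obeys both bans.

By (2), no coloring of $M$ uses only colors of $I$ on $K$, since its restriction to $K$ would extend to a coloring obeying all bans. Every list in $K$ meets $I$, so $K$ is not a single vertex. For $a\in I$, pick $x_a\in F_a$, with list $\{a,a^*\}$. Then $a^*\notin I$, and $\psi_a$ avoids $a^*$ on $K$. Therefore $|I|=2$, say $I=\{1,2\}$.

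The coloring $\psi_1$ does not obey $\beta_2$, so by (1) it avoids $2$ on $K$. Thus $K$ is bipartite, and $\psi_1$ gives one side $P$ color $1$ and the other side $Q$ the color $\gamma_1\in\{3,4\}\setminus\{1^*\}$. Similarly, $\psi_2$ colors the sides with $2$ and $\gamma_2\in\{3,4\}\setminus\{2^*\}$. We claim:
\begin{itemize}
\item[(3)] there are no colorings $\chi,\chi'$ of $M$ such that $\chi$ gives one side color $1$ and $\chi'$ gives the other side color $2$.
\end{itemize}
Suppose there are, and color these sides $1$ and $2$. This does not extend to $M$, as both colors lie in $I$. Bans from the same side are obeyed by $\chi$ or by $\chi'$. So some $\beta_{k,1}$ from the first side forces color $2$ on a vertex $z$. By (2), $z\notin F_2$. But then $\chi$ uses $1$ outside $F_1$ and $2$ outside $F_2$, so by (1) it obeys both bans. This contradiction proves (3).

By (3), $\psi_2$ gives $P$ color $2$ and $Q$ color $\gamma_2$. Suppose $\gamma_1=\gamma_2$, and color $K$ as in $\psi_1$. The bans from $P$ break neither $\beta_1$ nor $\beta_2$, by (2). The bans from $Q$ break neither, by the existence of $\psi_1$ and $\psi_2$. So this coloring extends to one obeying all bans, a contradiction.

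Hence $1^*\ne2^*$, and $x_1,x_2$ have disjoint lists. Both are complete to $K$, so every coloring of $M$ uses only two colors on $K$ and is constant on $Q$. A vertex of $Q$ has $1$ or $2$ in its list, so some coloring of $M$ gives $Q$ color $1$ or $2$. Together with $\psi_2$ or $\psi_1$, it contradicts (3). \qed

\begin{lemma}\label{cographs}
Colorability of an instance satisfying (*) can be decided in polynomial time.
\end{lemma}

\noindent\emph{Proof}. We use induction on the clique number $\omega\le4$ of $G[B]$. For $\omega=0$, Theorem~\ref{known}(a) applies. Otherwise choose $K$ and test the hypothesis of Lemma~\ref{delete}. If a pair $(v,a)$ fails, remove $a$ from $L(v)$. If none fails, delete $K$. Repeat.

Each test is a coloring problem on $M$ with smaller lists. If $K$ is a single vertex, we try all its colors. Otherwise $K$ is a join, being connected and $P_4$-free, and we try all ways of dividing the colors between its two sides. At most one side keeps big vertices, and its clique number is less than $\omega$. In both cases the induction hypothesis applies. \qed

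\section{Excluding $P_5+P_3+rP_1$}\label{sec_p5}

Let $H=P_5+P_3+rP_1$, and consider again the free vertices of a replicating instance. If they induce a $P_5$-free graph, we use Theorem~\ref{known}(b). If no induced $P_3$ contains a big vertex, then each component is a clique or has only small vertices, and we are done as well. So let $Q$ be an induced $P_5$, and let $P$ be an induced $P_3$ containing a big vertex $c$.

\begin{lemma}\label{split}
After renaming colors, the following holds. Let $X$ and $Y$ be the sets of vertices with lists $12$ and $34$, and let $R$ be the set of all other vertices. Then $G[R]$ is a disjoint union of cliques, and $G-X$ and $G-Y$ are $P_5$-free.
\end{lemma}

\noindent\emph{Proof}. In a model of a set containing $c$, the vertices $c_4,\ldots,c_{r+3}$ have no neighbors in other copies. So the remaining copies together induce no $P_5+P_3$. In particular, if the set contains a $P_5$, then each of its induced $P_3$'s has a linked vertex.

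Suppose that for each of the three classes there is an induced $P_3$ with no vertex of that class. Take a model of the union of these three paths, $P$ and $Q$. If $P$ has a linked vertex $v$ adjacent to $c$, with hub $w$, then $c_1v_1wv_2c_2$ is an induced $P_5$. Otherwise $P=cxv$, where $x$ is not linked and $v$ has a hub $w$, and $c_1x_1v_1wv_2$ is an induced $P_5$. In both cases, this path is anticomplete to the third copy of the $P_3$ that avoids the class of $v$, a contradiction. So we may assume that $G[R]$ is $P_3$-free.

Suppose that $G-Y$ contains an induced $P_5$, and take a model of this path together with $c$. The path has a linked vertex $v$, with a hub $w$. Their labels are complementary and neither is $34$, so neither is $12$. Lists contain labels, so $v_1wv_2$ is an induced $P_3$ in $R$, a contradiction. The same argument applies to $G-X$. \qed

\medskip
From now on, a \emph{clique} is a component of $G[R]$, and a \emph{block} is a component of $G[X]$ or $G[Y]$. We may assume that all blocks are bipartite. We describe the next construction for $X$; the one for $Y$ is the same with colors $3,4$.

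A vertex of $R$ is \emph{usable} if it has neighbors on at most one side of each block of $X$. Only usable vertices can get color $1$ or $2$. A usable vertex \emph{sees} the blocks in which it has neighbors. A block is \emph{shared} if it is seen from two different cliques. A \emph{zone} is a component of the graph induced by the shared blocks and the usable vertices that see one. Zones are $P_5$-free.

A \emph{state} of a zone is a coloring of its blocks, and $-\sigma$ arises from $\sigma$ by exchanging the two colors. For a vertex $k\in R$ of a zone, let $B(k)$ be the set of blocks of the zone that it sees. Let $\sigma_k$ be the coloring of these blocks that gives the neighbors of $k$ color $2$. If $k$ gets color $1$, the state must extend $\sigma_k$; if it gets color $2$, the state must extend $-\sigma_k$.

\begin{lemma}\label{zone}
If a zone meets at least three cliques, then one of the following holds for its vertices $k\in R$:
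\begin{itemize}
\item[(a)] all $\sigma_k$ are restrictions of one state, and all $B(k)$ have a common block;
\item[(b)] for all cliques $K$ but at most one, $\sigma_k$ is a whole state, the same for all $k\in K$.
\end{itemize}
\end{lemma}

\noindent\emph{Proof}. We work inside the zone, and call vertices of different cliques \emph{strangers}. A path \emph{through} a connected set means a shortest path with interior in that set. Contracting the blocks and the cliques gives a connected bipartite $P_5$-free graph, which has no induced $2P_2$. So the sets $\mathcal K(P)$ of cliques seeing the blocks $P$ are nested, and each has at least two members.

(1) \emph{For strangers $k,l$, the sets $B(k),B(l)$ are comparable.} Suppose $P\in B(k)\setminus B(l)$ and $Q\in B(l)\setminus B(k)$. No third clique $K'$ sees both $P$ and $Q$, since a path from $k$ to $l$ through $P\cup K'\cup Q$ would have at least five vertices. Also $B(k)\cap B(l)=\emptyset$, since a path through a common block would extend into $P$ and $Q$.

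Say $\mathcal K(P)\subseteq\mathcal K(Q)$. Then $\mathcal K(P)$ consists of the cliques of $k$ and $l$. Let a vertex $m$ of a third clique see a block $Z$. By nestedness, the clique of $l$ sees both $P$ and $Z$. The first observation, applied to $k$ and $m$, now gives $Z\in B(k)$. Hence no third clique sees $Q$, and by symmetry $Z\in B(l)$. This is a contradiction.

Two vertices \emph{disagree} on a block if they see it on opposite sides.

(2) \emph{Strangers that disagree on $P$ have the same neighbors in all other blocks.} A path between them through $P$ has at least four vertices, and any other neighbor of just one of them would extend it.

Suppose first that two vertices disagree on a block $P$. Then every vertex $m$ sees $P$. Otherwise some stranger $k$ of $m$ sees $P$, and $B(m)\subseteq B(k)$ by (1). A path from $m$ to $k$ through a block of $B(m)$ then extends by two vertices of $P$, giving a $P_5$. So the vertices fall into two nonempty groups, according to the side of $P$ that they see.

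At most one clique meets both groups. Indeed, let $k,k'$ lie in one clique and $l,l'$ in another, with $k,l$ in the first group and $k',l'$ in the second. A path from $k$ to $l'$ through $P$ has the form $kpql'$. Then $kpql'l$ or $k'kpll'$ is an induced $P_5$.

Discard the clique that meets both groups, if there is one. Any two of the remaining vertices are either disagreeing strangers, or both disagree with a common stranger. By (2), they have the same neighbors outside $P$. Every block is shared and so is seen by a remaining vertex. Thus (b) holds.

Now suppose that no two vertices disagree, so one state extends all $\sigma_k$. Choose $k$ with $B(k)$ minimal. If (a) fails, some $B(k')$ misses a block $P\in B(k)$. By (1), $k'$ is in the clique of $k$, and every stranger $l$ of $k$ has $B(l)\supseteq B(k)\cup B(k')$. Suppose such an $l$ misses a block $Z$. Some stranger $m$ of $k$ has a neighbor $z\in Z$. A path from $k$ to $m$ through $P$ extends by $k'$ and $z$, giving a $P_5$. So all strangers of $k$ see all blocks, and (b) holds. \qed

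\begin{lemma}\label{network}
Colorability of an instance as in Lemma~\ref{split} can be decided in polynomial time.
\end{lemma}

\noindent\emph{Proof}. A \emph{mode} of a clique $K$ is a coloring of $K$ that extends to $K\cup X\cup Y$. The clique meets at most one zone for $X$ and one for $Y$. If one is missing, we supply a private dummy zone with one block. On each of the two zones, a mode makes a \emph{demand}, namely the partial state that it forces, which may be empty. Blocks that are not shared concern only one clique. So we must choose a state for each zone, and for each clique a mode whose demands these states extend.

Regard the zones as nodes and the cliques as edges of a multigraph. An end of an edge is \emph{plain} if there is a state $\tau$ such that every demand at this end is $\tau$, $-\tau$ or empty. In case (a) of Lemma~\ref{zone}, with state $\tau$, we may replace every nonempty demand by whichever of $\pm\tau$ extends it; the common block ensures that this does not affect solvability. In case (b), all ends but one are already plain.

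A node with exactly two ends is suppressed: its two edges are replaced by one, whose modes are the feasible pairs of demands at the outer ends. If the two ends form a loop, we check that loop directly. Every edge still has a bounded number of modes, and now every node has at most one end that is not plain.

States at the two ends of an edge \emph{match} if they extend the demands of one mode. For a node $\alpha$, let $\mathcal S_\alpha$ consist of the set $\Omega_\alpha$ of all states and the sets $\{\tau\},\{-\tau\},\{\pm\tau\}$ for all plain ends at $\alpha$. Any two of these sets are nested or disjoint. Consider an edge from $\alpha$ to $\beta$ that is plain at $\beta$. For $S\subseteq\Omega_\alpha$, let $f(S)$ be the set of states of $\beta$ matching some state in $S$. Then $f(S)$ is empty or belongs to $\mathcal S_\beta$. If the end at $\alpha$ is not plain, we call the edge an \emph{arc} $\alpha\to\beta$. Each node has at most one outgoing arc.

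As in \cite{CCHS}, we use a variable $[\alpha,S]$ for each $S\in\mathcal S_\alpha$, saying that the state lies in $S$. We read $[\alpha,\emptyset]$ as false. The clauses are:
\begin{itemize}
\item[(1)] $[\alpha,\Omega_\alpha]$, and $\neg[\alpha,S]\vee\neg[\alpha,S']$ for disjoint $S,S'$;
\item[(2)] for an edge with two plain ends, with state $\tau$ at $\alpha$, the clauses $[\alpha,T]\vee[\beta,f(\Omega_\alpha\setminus T)]$ for $T=\{\tau\},\{-\tau\},\{\pm\tau\}$;
\item[(3)] for an edge with no plain end, $\neg[\alpha,S]\vee\neg[\beta,S']$ whenever no state in $S$ matches one in $S'$;
\item[(4)] for an arc $\alpha\to\beta$, the clauses $\neg[\alpha,S]\vee[\beta,f(S)]$;
\item[(5)] for a node $\alpha$ on a directed cycle, $\neg[\alpha,S]$ whenever the arcs of the cycle cannot all be matched with the state of $\alpha$ in $S$.
\end{itemize}
These can be computed in polynomial time, using dynamic programming over modes for (5). Every solution satisfies them.

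Conversely, take a satisfying assignment, and let $S_\alpha$ be the smallest set whose variable at $\alpha$ is true. We choose a state in $S_\alpha$ for every $\alpha$. Any such choice matches the edges with two plain ends. Indeed, if $\alpha$ has state $\sigma=\pm\tau$, use (2) with $T=\{-\sigma\}$, and otherwise with $T=\{\pm\tau\}$. In each case $[\alpha,T]$ is false and $f(\Omega_\alpha\setminus T)=f(\{\sigma\})$.

Edges with no plain end are pairwise disjoint, and (3) gives matching states for each. For an arc $\alpha\to\beta$, every state in $S_\beta$ is matched by a state in $S_\alpha$, by (4). So states can be chosen backwards along arcs, once the directed cycles have been treated.

Consider such a cycle. Suppose that, for one of its arcs $\alpha\to\beta$, a single state in $S_\alpha$ matches all of $S_\beta$. Then we choose this state and proceed backwards around the cycle. Otherwise, for every arc $\alpha\to\beta$ of the cycle, $|S_\beta|\ge2$ and no mode available to a state in $S_\alpha$ has an empty demand at $\beta$. Hence $f(S_\alpha)=S_\beta=\{\pm\tau\}$ for the state $\tau$ of that end. By (5), the cycle has a solution in which one node $\alpha$ has its state in $S_\alpha$. Following the arcs, the same then holds for every node of the cycle. \qed

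\section{Hard cases}\label{sec_hard}

Both reductions are from $3$-\textsc{SAT}. In each, we first build a graph with lists. Its vertices form sets $X,Y,A,B$ with lists $12,34,13,24$, respectively, and an independent set $C$ with lists of size three. We then \emph{complete} it as follows. We add all edges between $X$ and $Y$, and all edges between $A$ and $B$. We also add a clique $K=\{q_1,\ldots,q_4\}$, and join $q_i$ to every vertex whose list lacks $i$. We may assume that $q_i$ gets color $i$, so the $4$-colorings of the result are the list colorings of the original graph. Joining sets with disjoint lists to destroy induced paths is a device from \cite{CGKP,GPS}.

A set that meets both $X$ and $Y$ dominates $X\cup Y\cup K$, and similarly for $A$ and $B$. In both constructions, each of the sets
\[
X\cup A\cup C,\qquad X\cup B\cup C,\qquad Y\cup A\cup C,\qquad Y\cup B\cup C
\]
will induce a $P_5$-free graph. Hence:
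\begin{itemize}
\item[(**)] every induced $P_5$ outside $K$ meets both $X$ and $Y$, or both $A$ and $B$.
\end{itemize}

\begin{lemma}\label{hard1}
\fourcol\ is NP-complete for $(P_5+P_4)$-free graphs.
\end{lemma}

\noindent\emph{Proof}. Let $Y$ be an independent set with one vertex for each literal. For $u,u',u''\in Y\cup\{q_3,q_4\}$ and $\gamma\in\{3,4\}$, the gadget $\Gamma(u,u',u'';\gamma)$ is a new path $axcx'b$ with lists $13$, $12$, $\{1,2,\gamma\}$, $12$, $24$, together with the edges $ua$, $u'b$ and $u''c$.

If $u,u',u''$ have colors $3,4,\gamma$, then $x,x'$ are forced to $2,1$, and $c$ has no color. Otherwise the path can be colored: by $(3,1,2,1,2)$ if $u$ has color $4$, by $(1,2,1,2,4)$ if $u'$ has color $3$, and by $(1,2,\gamma,1,2)$ if $u''$ does not have color $\gamma$.

For each variable $y$, add $\Gamma(y,q_4,\bar y;3)$ and $\Gamma(q_3,y,\bar y;4)$. These force $y$ and $\bar y$ to differ. For each clause $y\vee y'\vee y''$, add $\Gamma(y,\bar y',y'';3)$. Now complete the graph. Reading color $4$ as true, we see that it is $4$-colorable exactly when the formula is satisfiable.

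The components of $X\cup A\cup C$ and $X\cup B\cup C$ have at most four vertices, and those of $X\cup C$ have three. The sets $Y\cup A\cup C$ and $Y\cup B\cup C$ induce unions of stars. So (**) holds. The set $A\cup B\cup C$ induces a complete bipartite graph and isolated vertices.

Suppose that an induced $P_5$, say $Q$, is anticomplete to an induced $P_4$, say $T$. By (**), $Q$ meets or dominates $K$, so $T$ avoids $K$. It suffices to show that $T$ lies in one of the $P_4$-free sets $X\cup C$, $Y\cup A\cup C$, $Y\cup B\cup C$ and $A\cup B\cup C$.

If $Q$ meets both $X$ and $Y$, then $T\subseteq A\cup B\cup C$. If $Q$ avoids $K$ and meets both $A$ and $B$, then it also meets $X$ or $Y$, so $T$ lies in $X\cup C$ or $Y\cup C$. It remains to consider $Q$ meeting $K$. If $Q$ contains $q_3$ or $q_4$, then $T$ lies in $Y\cup A\cup C$ or $Y\cup B\cup C$. If it contains both $q_1$ and $q_2$, then $T\subseteq X\cup C$. Finally, let $Q\cap K=\{q_2\}$, the case of $q_1$ being symmetric. Then $T\subseteq X\cup B\cup C$. A neighbor of $q_2$ on $Q$ lies in $A$ or $Y$, so $T$ lies in $X\cup C$ or $B\cup C$. \qed

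\begin{lemma}\label{hard2}
\fourcol\ is NP-complete for graphs that are both $(P_5+P_3+P_2)$-free and $(P_6+P_3)$-free.
\end{lemma}

\noindent\emph{Proof}. For each variable, take two adjacent vertices with list $12$, one for each literal. Color $1$ means true. For each clause, take a vertex $c$ with list $123$, and join its three literal vertices to $c$ by new paths. The interior vertices of these paths have, in order, the lists
\[
(24,\,34),\qquad(24,\,34,\,13),\qquad(24,\,34,\,13,\,12).
\]
Complete the graph.

Color $2$ on a literal forces the colors $4,3,1,2$ along its path, and these colors may be used whatever the literal's color. So three false literals put colors $3,1,2$ next to $c$, which then has no color. If one literal is true, we color its path with $2,4,3,1$ and the other two paths as above. This leaves a color for $c$. Hence the graph is $4$-colorable exactly when the formula is satisfiable.

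Each of $X\cup C$, $Y\cup C$, $A\cup C$, $B\cup C$ and $Y\cup B$ induces a graph of maximum degree at most one. The components of $X\cup A\cup C$, $Y\cup A\cup C$ and $Y\cup B\cup C$ have at most four vertices. Those of $X\cup B\cup C$ are trees of diameter at most three. So (**) holds.

Let an induced $P_5$, say $Q$, be anticomplete to an induced $P_3$, say $T$. Suppose that $Q$ meets $K$, so that $T$ avoids $K$. If $q_4\in Q$, then $T\subseteq Y\cup B$, which is impossible. Otherwise some $q_i\in Q$ has a neighbor $z$ on $Q$ in $X\cup Y\cup A\cup B$. Two of these four sets have $i$ in their list, and $z$ is complete to one of them. So $T$ lies in the union of $C$ and the other one, which is again impossible.

Thus $Q$ avoids $K$. By (**), we may assume that $Q$ meets both $X$ and $Y$; the case of $A$ and $B$ is the same. Then $T\subseteq A\cup B\cup C$, and $T$ meets both $A$ and $B$. Every vertex anticomplete to $Q\cup T$ therefore lies in $C$, so there is no $P_5+P_3+P_2$.

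An induced path that contains $Q$ and is anticomplete to $T$ lies in $X\cup Y\cup C$. Since $X$ is complete to $Y$, it has at most three vertices in $X\cup Y$, and they are consecutive. Since $C$ is independent, it has at most two further vertices. So there is no $P_6+P_3$. \qed

\section{Main theorem}

We can now put the pieces together.

\begin{theorem}\label{main}
Let $H$ be a graph. If $H$ is an induced subgraph of $P_6+rP_2$, $rP_4$ or $P_5+P_3+rP_1$ for some $r$, then one can decide in polynomial time whether a precoloring of an $H$-free graph extends to a $4$-coloring. Otherwise \fourcol\ is NP-complete for $H$-free graphs.
\end{theorem}

\noindent\emph{Proof}. The three algorithms are given in Sections~\ref{sec_p6}, \ref{sec_p4} and~\ref{sec_p5}. The problem is NP-complete if $H$ is not a linear forest \cite{EHK,Hol,LG} or contains $P_7$ \cite{Huang}. By Lemmas~\ref{hard1} and~\ref{hard2}, it is also NP-complete if $H$ contains an induced $P_5+P_4$, $P_6+P_3$ or $P_5+P_3+P_2$.

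Let $H$ be a linear forest containing none of these four graphs. If all its components have at most four vertices, it is an induced subgraph of some $rP_4$. Otherwise one component is $P_5$ or $P_6$, and all others have at most three vertices. If they all have at most two, $H$ is an induced subgraph of some $P_6+rP_2$. If one of them is $P_3$, then the long component is $P_5$ and the rest are single vertices. \qed

\begin{table}[ht]
\begin{tabular}{|c||c|c|c|c|c|c|c|}
\hline
$F=$ & none & $rP_1$ & $P_2$ & $rP_2$ & $P_3$ & $P_3+P_2$ & $P_4$ \\ \hline\hline
$t=4$ & P & P & P & P & P & P & P \\ \hline
$t=5$ & P & P & P & P & P & NPc & NPc \\ \hline
$t=6$ & P & P & P & P & NPc & NPc & NPc \\ \hline
$t\ge7$ & NPc & NPc & NPc & NPc & NPc & NPc & NPc \\ \hline
\end{tabular}
\vspace*{.2cm}
\caption{The complexity of $4$-colorability of $(P_t+F)$-free graphs.}\label{after}
\end{table}

\section{Conclusion}

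We have classified \fourcol\ of $H$-free graphs for every $H$, and Table~\ref{after} shows the completed picture. Precoloring extension has the same classification. Assuming $\mathrm P\ne\mathrm{NP}$, the minimal hard linear forests are $P_7$, $P_5+P_4$, $P_6+P_3$ and $P_5+P_3+P_2$.

The degrees of our polynomials come from Ramsey's theorem and from the number of patterns, and they are very large. It would be interesting to find practical algorithms for small cases such as $P_4+P_2$ and $P_6+P_1$. Our algorithm for $P_6+rP_2$ relies on \cite{CSZ} when the input has no induced $P_6$. We do not know whether replication also gives a short proof of that theorem.

\end{document}
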